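# Instability of the Batchelor vortex for every swirl number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Batchelor trailing vortex, that is, the Lamb–Oseen vortex carrying a Gaussian axial jet of strength $1/q$, at high Reynolds number $\nu^{-1}$. Strong swirl suppresses the known inviscid instabilities of this flow, and it was long regarded as stable for large $q$. The computations of Fabre and Jacquin (J. Fluid Mech. 500, 2004) led to the opposite conjecture: viscosity destabilizes the vortex for every $q$. We prove this conjecture. The linearized Navier–Stokes operator has an unstable eigenvalue as soon as $\nu\le c(1+q)^{-4}$, and the same holds for a general class of columnar vortices. For the unforced vortex, which spreads by diffusion, some perturbations of finite energy are amplified by a factor $\exp(c\nu^{-1/2})$, in both the linearized and the nonlinear equations. The proof of this amplification uses a variant of the freezing of coefficients in time that Chen, Wei and Zhang developed for the 3D Couette flow.

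## 1. Introduction

The stability of a straight vortex column is one of the oldest questions in fluid mechanics, going back to Kelvin [Kel]. A vortex shed by a wing also carries a flow along its axis. The standard model of such a vortex, due to Batchelor [Bat], is

$$
U=r\,\Omega(\nu t,r)\,e_\theta+q^{-1}W(\nu t,r)\,e_3, \tag{1.1}
$$

$$
\Omega(\tau,r)=\frac{1-e^{-r^2/(1+4\tau)}}{r^2},\qquad W(\tau,r)=\frac{e^{-r^2/(1+4\tau)}}{1+4\tau}. \tag{1.2}
$$

Here $(r,\theta,x_3)$ are cylindrical coordinates, $\nu>0$ is the viscosity and $q>0$ is the swirl number. This is an exact solution of the Navier–Stokes equations in $\mathbb R^3$. For $q=\infty$ it is the Lamb–Oseen vortex.

For weak swirl the flow is unstable without viscosity. Lessen, Singh and Paillet [LSP] computed unstable modes up to $q\approx1.5$, and Leibovich and Stewartson [LS] derived an instability criterion which covers $q<\sqrt2$. Much weaker inviscid modes were found up to $q\approx2.31$ [SB, He]. The viscous modes computed in [Kh, MP] are also confined to moderate $q$. All of this suggested that a strong enough swirl stabilizes the vortex.

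Fabre and Jacquin [FJ] then found numerically a family of viscous modes, concentrated near the axis, which is unstable far beyond these values. Similar modes had been described for swirling pipe flow in [SNB]. The computations, and the formal asymptotics of Le Dizès and Fabre [LF, FL], support the following conjecture.

*For every swirl number, the Batchelor vortex is linearly unstable when the Reynolds number is large enough.*

The rigorous theory has so far covered the two ends of the range of $q$. For $q=\infty$, Gallay and Wayne [GW] proved stability under planar perturbations. The corresponding enhanced dissipation was obtained by Li, Wei and Zhang [LWZ] and by Gallay [Ga]. Gallay and Smets [GS] proved spectral stability for the 3D Euler equations. For sufficiently weak swirl, Albritton and Ożański [AO] constructed the inviscid unstable modes predicted in [LS]. To our knowledge, no instability has been proved for large $q$.

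This paper proves the conjecture, for a class of profiles containing (1.2). Let $Z_0,W_0$ be real radial Schwartz functions on $\mathbb R^2$, and define $U$ by (1.1) with

$$
Z=e^{\tau\Delta}Z_0,\qquad W=e^{\tau\Delta}W_0,\qquad \Omega=r^{-2}\int_0^rZ(\tau,r')\,r'\,dr' .
$$

Writing $\Omega_0=\Omega(0,\cdot)$, we assume that

$$
\Omega_0(r)<\Omega_0(0)=1\ \ \text{for } r>0,\qquad \Omega_0''(0)=-1,\qquad W_0''(0)=-2. \tag{1.3}
$$

The three numerical values are normalizations. If $\Omega_0(0)>0$, $\Omega_0''(0)<0$ and $W_0''(0)\ne0$, they are achieved by a choice of units, of $q$, and of the direction of $x_3$. The Batchelor vortex corresponds to $Z_0=2e^{-r^2}$ and $W_0=e^{-r^2}$.

A perturbation $u$ of $U$ satisfies

$$
\partial_tu-\nu\Delta u+U\cdot\nabla u+u\cdot\nabla U+\nabla p=-\mathbb P(u\cdot\nabla u),\qquad \operatorname{div}u=0, \tag{1.4}
$$

where $\mathbb P$ is the Leray projection. The conjecture concerns the eigenvalue problem with $U$ frozen at $t=0$:

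$$
\sigma u-\nu\Delta u+U\cdot\nabla u+u\cdot\nabla U+\nabla p=0,\qquad \operatorname{div}u=0. \tag{1.5}
$$

**Theorem 1.1.** *Assume (1.3). There is an integer $m_0$ such that, for every integer $m\ge m_0$, there are constants $c,k_0>0$, depending only on $m,Z_0,W_0$, with the following property. If*

$$
q>0,\qquad 0<\nu\le c(1+q)^{-4},\qquad k=-k_0\,q\,\nu^{1/2},
$$

*then (1.5) has a solution $u=\hat u(x_1,x_2)e^{ikx_3}$ of azimuthal wave number $m$, with $0\ne\hat u\in H^\infty(\mathbb R^2)$ and*

$$
\operatorname{Re}\sigma\ge c\,\nu^{1/2}.
$$

The second result shows that the instability survives the diffusion of the vortex.

**Theorem 1.2.** *Let $U$ be the Batchelor vortex (1.1)–(1.2), and fix $q_0>0$ and $l\ge3$. There are constants $c,C>0$, depending only on $q_0$ and $l$, such that the following holds. If $q\ge q_0$ and $0<\nu\le c(1+q)^{-4}$, there is a real divergence-free field $u_*\in H^\infty(\mathbb R^3)$ with $\|u_*\|_{H^l}=1$ and with these two properties.*

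- *Linear growth. The solution of the linearization of (1.4) with initial value $u_*$ satisfies, at some time $t\le\nu^{-1}$,*
$$\|u(t)\|_{L^2}\ge \exp(c\nu^{-1/2}).$$

- *Nonlinear growth. If $\exp(-c\nu^{-1/2})\le\delta\le\nu^{C}$, the solution of (1.4) with initial value $\delta u_*$ is smooth up to a time $t\le C\nu^{-1/2}\log(1/\delta)$ at which*
$$\|u(t)\|_{L^2}=\delta^{2/3}.$$

We add four comments.

1. The Reynolds number based on the jet is $Re=(q\nu)^{-1}$. For large $q$, our condition reads $q\le c\,Re^{1/3}$. This is the scaling of the critical swirl number predicted in [FJ, FL]. We do not prove stability beyond it.

2. Taking $q\sim\nu^{-1/4}$, we see that a Gaussian axial jet of size $C\nu^{1/4}$ makes the Lamb–Oseen vortex unstable in three dimensions.

3. For the Couette flow, perturbations of size $c\nu$ are amplified at most by a power of $\nu^{-1}$ [CWZ]. Theorem 1.2 excludes such a statement for the Batchelor vortex, whatever power of $\nu$ is taken as the threshold.

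4. The modes we construct need not be the most unstable ones. The formal theory [LF] predicts growth rates of order $\nu^{1/3}$ for $k$ of order one, and also unstable modes with small $m$. We treat neither, and Theorem 1.2 does not follow the perturbation up to amplitude one.

**Notations.**

- In Sections 2–6 and 8, $\Delta$ and $\nabla$ act on $\mathbb R^2$, and $\|\cdot\|$ is the $L^2(\mathbb R^2)$ norm or the associated operator norm. We write $u=(u_h,u_3)$ and $\nabla^\perp=(-\partial_2,\partial_1)$.
- $L^2_m$ is the subspace of functions $f(\rho)e^{im\theta}$ in $L^2(\mathbb R^2)$. We identify them with their radial parts, and set $H=L^2_m\times L^2_m$.
- $K=(-\Delta)^{-1}$ on $L^2_m$; see Lemma 8.1.
- Constants $c,C$ never depend on $\nu$ or $q$. They may depend on $m$ and on the profiles, unless the contrary is stated.

## 2. Mechanisms behind the instability

This section is only a guide and is not used in the proofs.

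### 2.1. Coupling of the jet and the rotation

A radial velocity displaces the jet and so creates axial velocity, as in the lift-up effect for shear flows. If this axial velocity depends on $x_3$, it stretches the vortex and creates axial vorticity, which in turn induces a radial velocity. For small $|k|$ and $km<0$ the feedback is positive. On a length scale $\varepsilon$ near the axis, its rate is of order $\varepsilon(|k|/q)^{1/2}$.

### 2.2. Mixing and enhanced dissipation

Differential rotation opposes this feedback, but it degenerates on the axis. On the scale $\varepsilon$, mixing acts at the rate $\varepsilon^2$ and diffusion at the rate $\nu\varepsilon^{-2}$. The three effects balance when

$$
\varepsilon\sim\nu^{1/4},\qquad |k|\sim q\nu^{1/2}.
$$

Their common rate $\nu^{1/2}$ is much larger than the rate $\nu$ at which the vortex spreads.

### 2.3. Destabilizing effect of viscosity

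The inviscid problem near the axis has a neutral mode which is singular at a critical radius. Viscosity shifts the growth rate of a mode by $-\nu$ times its mean squared wave number. For the singular mode, this mean has to be computed along a complex path, and it turns out to be negative. Hence viscosity produces growth.

## 3. Key ideas and ingredients of the proof

### 3.1. Reformulation of the perturbation system

We use the axial velocity $u_3$ and the axial vorticity $\omega_3=\partial_1u_2-\partial_2u_1$. Consider their components proportional to $e^{i(m\theta+kx_3)}$, with $m\ge2$ and $k\ne0$, and put $\Sigma=m\Omega+kW/q$. The linear part of (1.4) gives

$$
\begin{aligned}
&\big(\partial_t+i\Sigma-\nu(\Delta-k^2)\big)\omega_3+Z'u_r-ikZu_3+ikq^{-1}W'u_\theta=0,\\
&\big(\partial_t+i\Sigma-\nu(\Delta-k^2)\big)u_3+q^{-1}W'u_r+ikp=0,
\end{aligned} \tag{3.1}
$$

where a prime denotes $\partial_r$. The system is closed by

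$$
u_h=-\nabla^\perp K\omega_3+ik\nabla Ku_3, \tag{3.2}
$$

$$
p=2(k^2-\Delta)^{-1}\big(\operatorname{div}Q_h+ikQ_3\big),\qquad Q_h=u_h\cdot\nabla U_h,\qquad Q_3=q^{-1}W'u_r. \tag{3.3}
$$

### 3.2. Scaling near the axis

Define $\varepsilon,h,\kappa$ and the variables $y,\rho,s$ by

$$
\nu=\frac m2\varepsilon^4,\qquad k=-\frac{hmq\varepsilon^2}{16},\qquad \kappa=\frac{4k}{mq}=-\frac{h\varepsilon^2}4,
$$

$$
(x_1,x_2)=\varepsilon y,\qquad \rho=|y|,\qquad s=\frac m2\varepsilon^2t. \tag{3.4}
$$

Then $\tau=\nu t=\varepsilon^2s$. The new unknown is

$$
f=(\zeta,\eta)=\exp\Big(i\int_0^t\Sigma(\nu t',0)\,dt'\Big)\Big(\omega_3,\ \frac q4u_3\Big)(t,\varepsilon y).
$$

With $K$ now acting in $y$, formula (3.2) reads

$$
ru_r=im\varepsilon^2\big(K\zeta+\kappa\rho\partial_\rho K\eta\big),\qquad
ru_\theta=-\varepsilon^2\big(\rho\partial_\rho K\zeta+m^2\kappa K\eta\big). \tag{3.5}
$$

Introduce the following coefficients, all evaluated at $r=\varepsilon\rho$:

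$$
V=\frac{2}{\varepsilon^2}\big(\Omega(\tau,0)-\Omega(\tau,r)\big),\qquad g_1=-\frac{Z'}{4r},\qquad g_2=\frac Z2,\qquad g_3=-\frac{W'}{2r}.
$$

Substituting (3.5) into (3.1), we obtain $\partial_sf=A(\varepsilon^2s)f$, where

$$
A(\tau)f=(\Delta+iV)f+i\begin{pmatrix}8g_1K\zeta-hg_2\eta\\ g_3K\zeta\end{pmatrix}+\mathcal Rf \tag{3.6}
$$

and

$$
\begin{aligned}
\mathcal Rf={}&\Big(-\varepsilon^2k^2+\frac{i\kappa}{2\varepsilon^2}\big(W(\tau,0)-W(\tau,\varepsilon\rho)\big)\Big)f\\
&+i\kappa\begin{pmatrix}8g_1\rho\partial_\rho K\eta-g_3\rho\partial_\rho K\zeta-m^2\kappa g_3K\eta\\ g_3\rho\partial_\rho K\eta\end{pmatrix}
+\frac{ihq^2}{32}\begin{pmatrix}0\\ p(\varepsilon\,\cdot)\end{pmatrix}.
\end{aligned} \tag{3.7}
$$

Here $p$ is computed from $f$ by (3.3) and (3.5). The domain of $A(\tau)$ is $H\cap H^2(\mathbb R^2)^2$, with the norm

$$
\|f\|_D=\|\Delta f\|+\|\varpi f\|+\|f\|,\qquad \varpi=\min(\rho^2,\varepsilon^{-2}).
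$$

At $\tau=0$, assumption (1.3) gives $V\to\rho^2$ and $g_j\to1$ locally uniformly as $\varepsilon\to0$. This leads to the model operator

$$
A_*=\Delta+i\rho^2+i\begin{pmatrix}8K&-h\\ K&0\end{pmatrix},\qquad D_*=\{f\in H:\ \Delta f,\ \rho^2f\in H\}. \tag{3.8}
$$

### 3.3. Ingredients of the proof

The freezing of coefficients in Section 6 is a variant of that in the work of Chen, Wei and Zhang [CWZ] on the Couette flow. They place the streamwise-independent part of the flow in the linear operator. They derive resolvent estimates for the resulting coupled system by comparison with an explicit model. They then freeze the coefficients in time, and treat their variation as a force through the Laplace transform. Here the axial jet is analogous to their streak, and we use freezing to prove growth instead of decay.

There are three steps.

- **The model is unstable (Section 4).** Reduced problems on the scale $\nu^{1/4}$ were derived formally and solved numerically in [SNB, FL]. Inviscid modes near the axis appear in [SB], and weakly unstable singular ones in [FL]. We turn such a mode into an isolated eigenvalue by complex scaling [AC], a tool used for Oseen-type operators in [GGN, LWZ]. We then compute its viscous correction exactly.

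- **The full resolvent is close to that of the model (Section 5).** The nonlocal term is of the same order as the transport term at every scale between $\varepsilon$ and $1$. Its relative bound is $O(m^{-2})$, which is why we take $m\ge m_0$.

- **The frozen resolvent controls the true evolution (Section 6).** We have resolvent estimates only near one eigenvalue, and no useful upper bound for the evolution. We therefore apply the freezing argument to the adjoint equation, on a closed contour. The iteration is stopped after about $\nu^{-1/2}$ steps, as in adiabatic theory [Ne].

## 4. Resolvent estimates and an unstable eigenvalue for the model system

Throughout this section $m\ge10$. By Lemma 8.1,

$$
\|K\zeta\|\le\tfrac1{99}\|\rho^2\zeta\|,\qquad \|(8K\zeta,K\zeta)\|\le\tfrac1{11}\|\rho^2\zeta\|. \tag{4.1}
$$

**Proposition 4.1.** *For every $h>0$, the operator $A_*$ has compact resolvent. There is $h_0>0$ such that, for $h=h_0$, it has an eigenvalue $z_0$ with $\operatorname{Re}z_0>0$.*

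For $\mu>0$ and $\beta\in\mathbb C$, define on $D_*$

$$
B(\mu,\beta)=e^{2i\beta}\rho^2-i\mu e^{-2i\beta}\Delta+\begin{pmatrix}8e^{2i\beta}K&-1\\ e^{2i\beta}K&0\end{pmatrix}.
$$

The dilation $\rho\mapsto h^{1/2}\rho$ shows that

$$
A_*\ \text{ is unitarily equivalent to }\ ih\,B(h^{-2},0). \tag{4.2}
$$

So we look for an eigenvalue of $B(\mu,0)$ with negative imaginary part.

### 4.1. Complex scaling

**Lemma 4.2.** *For $\mu>0$ and $0\le\beta\le\pi/8$, the operator $B(\mu,\beta)$ has compact resolvent, and its spectrum does not depend on $\beta$.*

*Proof.* Write $B(\mu,\beta)=ie^{-2i\beta}S+M$, where $M$ is the matrix term and $S=-\mu\Delta+e^{i(4\beta-\pi/2)}\rho^2$. By Lemma 8.2 and (4.1),

$$
\|M(S+R)^{-1}\|\le\tfrac1{11}(2+C/R)+1/R<1
$$

for large $R$. Hence $B(\mu,\beta)+ie^{-2i\beta}R$ is an isomorphism from $D_*$ onto $H$. This remains true for complex $\beta$ near $[0,\pi/8]$. The embedding $D_*\subset H$ is compact, so we have a holomorphic family of type (A) with compact resolvent.

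The eigenvalues of such a family are locally branches of analytic functions of $\beta$, with at most algebraic singularities [Ka, Ch. VII]. For real $t$, the unitary dilation $f\mapsto e^tf(e^t\cdot)$ conjugates $B(\mu,\beta)$ to $B(\mu,\beta-it)$. The branches are thus constant in the imaginary direction, and therefore constant. ∎

From now on $\beta=\pi/8$. Put $X=e^{i\pi/8}\rho$, $\Delta_X=e^{-i\pi/4}\Delta$ and $K_X=e^{i\pi/4}K$, so that

$$
B_\mu:=B(\mu,\pi/8)=X^2-i\mu\Delta_X+\begin{pmatrix}8K_X&-1\\ K_X&0\end{pmatrix},\qquad X^2-i\mu\Delta_X=e^{i\pi/4}(\rho^2-\mu\Delta).
$$

We define $B_0$ by the same formula with $\mu=0$, on $\{f\in H:\rho^2f\in H\}$. It is closed by (4.1).

### 4.2. The inviscid mode

Let

$$
a=\frac{m+\sqrt{m^2+8}}2,\qquad n=a+1,\qquad \lambda_0=\frac1{4an},\qquad T=X^2-\lambda_0 .
$$

Then $a(a-m)=2$. The function $T$ does not vanish, and we define its powers using $\arg T\in(0,\pi]$. We use the bilinear form $(f,g)=\int_0^\infty f\cdot g\,\rho\,d\rho$ on radial parts. Both $K$ and $\Delta$ are symmetric for this form.

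**Lemma 4.3.** *Let $\eta_0=X^mT^{-n}$, and set*

$$
f_0=\Big(8\eta_0+\frac{\eta_0}T,\ \eta_0\Big),\qquad f^\dagger=\Big(\eta_0,\ \frac{\eta_0}T\Big).
$$

*Then $\ker(B_0-\lambda_0)=\mathbb Cf_0$, and $((B_0-\lambda_0)f,f^\dagger)=0$ for every $f$ in the domain of $B_0$. Moreover $(f_0,f^\dagger)\ne0$, and*

$$
\frac{(f_0,-\Delta_Xf^\dagger)}{(f_0,f^\dagger)}=-c_m\qquad\text{with } c_m>0. \tag{4.3}
$$

*Proof.* **Step 1. The eigenfunctions.** Direct differentiation gives, for real $\alpha$,

$$
\Delta_X(X^mT^{-\alpha})=4\alpha X^m\big[(\alpha-m)T^{-\alpha-1}+(\alpha+1)\lambda_0T^{-\alpha-2}\big]. \tag{4.4}
$$

Taking $\alpha=a$, we get $\Delta_X(T\eta_0)=8\eta_0+\eta_0/T$. The function $T\eta_0e^{im\theta}$ is smooth on $\mathbb R^2$ and decays like $\rho^{-\sqrt{m^2+8}}$. Hence $f_0,f^\dagger\in D_*$, and Lemma 8.1 gives

$$
K_X(8\eta_0+\eta_0/T)=-T\eta_0. \tag{4.5}
$$

It follows at once that $(B_0-\lambda_0)f_0=0$. For $f=(\zeta,\eta)$, (4.5) also gives

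$$
((B_0-\lambda_0)f,f^\dagger)=\big(\zeta,\ T\eta_0+K_X(8\eta_0+\eta_0/T)\big)+(\eta,\ \eta_0-\eta_0)=0.
$$

Conversely, let $(\zeta,\eta)\in\ker(B_0-\lambda_0)$ and $\Psi=K_X\zeta$. Then $\eta=-\Psi/T$ and $\zeta=-8\Psi/T-\Psi/T^2$, so that

$$
\Delta_X\Psi=(8T^{-1}+T^{-2})\Psi.
$$

This equation has a regular singular point at $\rho=0$, with exponents $\pm m$. Its square integrable solutions therefore form a space of dimension at most one.

**Step 2. The integrals.** For $\alpha>m+1$, let $I(\alpha)=\int_0^\infty X^{2m}T^{-\alpha}\rho\,d\rho$. Integrating the derivative of $X^{2m+2}T^{-\alpha}$ gives

$$
I(\alpha+1)=-\frac{\alpha-m-1}{\alpha\lambda_0}\,I(\alpha). \tag{4.6}
$$

Put $I=I(2n)$ and $d=2n-m-1$. In the variable $X^2$, rotate the ray of integration through the upper half-plane onto the negative axis. This shows that $I$ is a nonzero multiple of $\int_0^\infty t^m(t+\lambda_0)^{-2n}dt$, so $I\ne0$.

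By (4.6) and $\lambda_0^{-1}=4an$,

$$
(f_0,f^\dagger)=8I+2I(2n+1)=-4(ad-2)\,I.
$$

By (4.4) and (4.6),

$$
(\eta_0,-\Delta_X\eta_0)=-4n\big[(n-m)I(2n+1)+(n+1)\lambda_0I(2n+2)\big]=-\frac{2nd(m+1)}{(2n+1)\lambda_0}\,I,
$$

$$
(\eta_0/T,-\Delta_X\eta_0)=-4n\big[(n-m)I(2n+2)+(n+1)\lambda_0I(2n+3)\big]=\frac{d(d+1)(m+1)}{(2n+1)\lambda_0^2}\,I.
$$

Consequently

$$
(f_0,-\Delta_Xf^\dagger)=8(\eta_0,-\Delta_X\eta_0)+2(\eta_0/T,-\Delta_X\eta_0)=\frac{8nd(m+1)(ad+a-2)}{(2n+1)\lambda_0}\,I.
$$

Since $a>m$ and $d>m$, we obtain (4.3) with

$$
c_m=\frac{2nd(m+1)(ad+a-2)}{(2n+1)(ad-2)\lambda_0}>0.\qquad ∎
$$

### 4.3. The limit of vanishing viscosity

**Lemma 4.4.** *Let $\mathcal O=\{\lambda\ne0:|\arg\lambda|<\pi/12\}$, and let $\mu_j\ge0$ tend to $0$. Then the operators $B_{\mu_j}$, with limit $B_0$, satisfy hypotheses (H1)–(H3) of Lemma 8.3 on $\mathcal O$.*

*Proof.* **(H1).** Lemma 8.2 and (4.1) give $\|\rho^2f\|\le C(\|B_\mu f\|+\|f\|)$, uniformly for $0\le\mu\le1$. So if $f_j\rightharpoonup f$ and $B_{\mu_j}f_j\rightharpoonup g$, then $\rho^2f\in H$. Passing to the limit in distributions gives $B_0f=g$.

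**(H2).** Let $\lambda_j\to\lambda\in\mathcal O$, and put $R_j=(e^{i\pi/4}(\rho^2-\mu_j\Delta)-\lambda_j)^{-1}$. The angle between $\lambda_j$ and the ray $e^{i\pi/4}\mathbb R_+$ is at least $\pi/6$. By the spectral theorem,

$$
\|R_j\|\le2/|\lambda_j|,\qquad \|(\rho^2-\mu_j\Delta)R_j\|\le2,
$$

and the same bounds hold for $R_j^*$. For large $j$, Lemma 8.2 then gives

$$
\|\rho^2R_j\|\le5,\qquad \|R_j\mathbf 1_{\rho>L}\|=\|\mathbf 1_{\rho>L}R_j^*\|\le5L^{-2}\quad(L>0). \tag{4.7}
$$

Suppose that $f_j=(\zeta_j,\eta_j)\rightharpoonup0$ and $(B_{\mu_j}-\lambda_j)f_j\to0$. With errors tending to zero in $L^2$,

$$
\zeta_j=R_j\big(-8K_X\zeta_j+\eta_j+o(1)\big),\qquad \eta_j=R_j\big(-K_X\zeta_j+o(1)\big). \tag{4.8}
$$

The first equation, together with (4.1) and (4.7), gives

$$
\|\rho^2\zeta_j\|\le\tfrac{40}{99}\|\rho^2\zeta_j\|+5\|\eta_j\|+o(1). \tag{4.9}
$$

Thus $K\zeta_j$ is bounded in $L^2$, hence in $H^2$. It converges weakly to zero, and therefore strongly on bounded sets. The second equation in (4.8) and the second bound in (4.7) now show that $\eta_j\to0$. Then $K\zeta_j\to0$ by (4.9) and (4.1), and $\zeta_j\to0$ by (4.8).

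**(H3).** For $\mu_j>0$ this follows from Lemma 4.2. For $B_0$, apply (H2) with $\mu_j=0$ and $\lambda_j=\lambda$. It shows that $B_0-\lambda$ has closed range and finite-dimensional kernel for every $\lambda\in\mathcal O$. For large $\lambda>0$, the operator $B_0-\lambda$ is invertible by (4.1) and a Neumann series. The Fredholm criterion recalled in Section 8.3 gives (H3). ∎

### 4.4. Proof of Proposition 4.1

The compactness of the resolvent follows from (4.2) and Lemma 4.2.

Take $\mu_j\downarrow0$. By Lemmas 4.3, 4.4 and 8.3, the operators $B_{\mu_j}$ have eigenvalues $\lambda_j\to\lambda_0$. Let $f_j$ be corresponding eigenvectors of norm one. Along a subsequence they converge weakly. The limit lies in $\ker(B_0-\lambda_0)$ by (H1), and it is nonzero by (H2). It is therefore a nonzero multiple of $f_0$.

Pairing the eigenvalue equation with $f^\dagger$ gives

$$
(\lambda_j-\lambda_0)(f_j,f^\dagger)=i\mu_j(f_j,-\Delta_Xf^\dagger).
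$$

By (4.3), it follows that

$$
\lambda_j=\lambda_0-ic_m\mu_j+o(\mu_j).
$$

Since $\lambda_0$ is real, we may fix $j$ with $\operatorname{Im}\lambda_j<0$. By Lemma 4.2, $\lambda_j$ is an eigenvalue of $B(\mu_j,0)$. In view of (4.2), the proposition holds with $h_0=\mu_j^{-1/2}$ and $z_0=ih_0\lambda_j$. ∎

## 5. Resolvent estimates for the full linearized system

At $\tau=0$ the profiles satisfy

$$
\begin{gathered}
|\Omega(\tau,0)-\Omega(\tau,r)|+|W(\tau,0)-W(\tau,r)|\le C\min(r^2,1),\\
|g_1|+|g_2|+|g_3|+|\nabla_xU_h|+r|W'|\le C(1+r^2)^{-1}.
\end{gathered} \tag{5.1}
$$

By (1.3) and the decay of $\Omega_0$ at infinity, we also have, at $\tau=0$,

$$
c\,\varpi\le V\le C\varpi,\qquad |\nabla_yV|^2\le CV. \tag{5.2}
$$

The constants in (5.1) and (5.2) depend on neither $\varepsilon$ nor $m$. Hence, by (8.2), there is $m_0\ge10$ such that

$$
\|(8g_1K\zeta,\ g_3K\zeta)\|\le\tfrac18\|V\zeta\|\qquad\text{for } \tau=0,\ m\ge m_0,\ \varepsilon>0. \tag{5.3}
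$$

We fix $m\ge m_0$, and take $h_0,z_0$ from Proposition 4.1. From now on $A_*$ denotes the model operator with $h=h_0$.

**Proposition 5.1.** *There are $b\in(0,\operatorname{Re}z_0/5]$, $c_0\in(0,h_0/2]$ and $f_*,g_*\in H$, with $f_*\in C_c^\infty(\mathbb R^2\setminus\{0\})^2$, such that the following holds whenever*

$$
\varepsilon(1+q)\le c_0,\qquad |h-h_0|\le c_0. \tag{5.4}
$$

*The annulus $\mathcal A=\{b\le|z-z_0|\le3b\}$ lies in the resolvent set of $A(0)$, and*

$$
\|(z-A(0))^{-1}g\|_D\le C\|g\|\qquad(z\in\mathcal A). \tag{5.5}
$$

*The Riesz projection $P$ of $A(0)$ for the circle $\Gamma=\{|z-z_0|=2b\}$ satisfies*

$$
|\langle Pf_*,g_*\rangle|\ge1. \tag{5.6}
$$

*Moreover, $A(0)$ has an eigenvalue in the disc $|z-z_0|<b$.*

We begin with the remainder.

**Lemma 5.2.** *Suppose that $\varepsilon\le1$, $0<h\le2h_0$, and that the profiles, possibly complex valued, satisfy (5.1). Then*

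$$
\|\mathcal Rf\|\le C\varepsilon^2(1+q)^2\big(\|\varpi f\|+\|f\|\big).
$$

*Proof.* We have $|\kappa|\le C\varepsilon^2$ and $|k|\le Cq\varepsilon^2$. The first line of (3.7) is thus controlled by (5.1). The terms containing $K$ are controlled by (5.1) and Lemma 8.1. It remains to show that

$$
\|p(\varepsilon\,\cdot)\|\le C\varepsilon^2\|\varpi f\|. \tag{5.7}
$$

We argue by duality in the original variables. For $g\in L^2_m$, let $\psi=(k^2-\Delta)^{-1}g$. Then $\|\Delta\psi\|\le\|g\|$ and $\psi=K(-\Delta\psi)$. Lemma 8.1 gives

$$
\|r^{-1}\nabla\psi\|+\|r^{-2}\psi\|\le C\|g\|.
$$

By (3.3), $\langle p,g\rangle=-2\langle Q_h,\nabla\psi\rangle+2ik\langle Q_3,\psi\rangle$. Using (5.1) and $|k|/q\le C$, we get

$$
\|p\|\le C\big(\|rQ_h\|+|k|\,\|r^2Q_3\|\big)\le C\big\|(1+r^2)^{-1}\,r\,u_h\big\|.
$$

We now rescale both sides and apply (3.5) and Lemma 8.1. This proves (5.7). ∎

*Proof of Proposition 5.1.* Write $A=A(0)$.

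**Step 1. An a priori estimate.** We use Lemma 8.2 with $\mu=1$ and $\vartheta=-\pi/2$, together with (5.2), (5.3) and Lemma 5.2. If $c_0$ is small, this gives

$$
\|\Delta f\|+\|Vf\|\le2\|Af\|+\tfrac12\|Vf\|+C\|f\|.
$$

Therefore

$$
\|f\|_D\le C\big(\|Af\|+\|f\|\big). \tag{5.8}
$$

The same bounds and a Neumann series show that $R-A$ is invertible for a large $R>2|z_0|$, independent of $\varepsilon,q,h$. Let $\mathcal O=\{|z|<2R\}$.

For $L\le\varepsilon^{-1}$ we have

$$
\|\mathbf 1_{\rho>L}f\|\le L^{-2}\|f\|_D. \tag{5.9}
$$

Taking $L$ large and then $c_0$ small, we deduce from (5.8) that

$$
\|f\|_D\le C\big(\|(z-A)f\|+\|\mathbf 1_{\rho\le L}f\|\big)\qquad(z\in\mathcal O).
$$

By Rellich's theorem, $z-A$ has closed range and finite-dimensional kernel for $z\in\mathcal O$. Hence $A$ satisfies (H3). So does $A_*$, by Proposition 4.1.

**Step 2. Convergence to the model.** Let $A_j$ correspond to parameters with $\varepsilon_j(1+q_j)\to0$ and $h_j\to h_0$. Suppose that $f_j\rightharpoonup f$ and that $A_jf_j$ is bounded. By (5.8), the norms $\|f_j\|_D$ are bounded. Then (5.9) and Rellich's theorem give $f_j\to f$ in $H$, which proves (H2).

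By lower semicontinuity, $f\in D_*$. Also $\mathcal Rf_j\to0$ by Lemma 5.2, and $K\zeta_j\to K\zeta$ locally in $L^2$ by Lemma 8.1. Thus $A_jf_j\to A_*f$ in distributions, which proves (H1).

**Step 3. Conclusion.** Choose $b\le\operatorname{Re}z_0/5$ so small that $z_0$ is the only spectral point of $A_*$ in $|z-z_0|\le3b$. Its Riesz projection $P_*$ is nonzero. By density, we can choose $f_*,g_*$ as in the statement with $\langle P_*f_*,g_*\rangle=2$.

Consider any sequence as in Step 2. By Lemma 8.3, for large $j$ the resolvents are uniformly bounded on $\mathcal A$, the operator $A_j$ has an eigenvalue in $|z-z_0|<b$, and $\langle P_jf_*,g_*\rangle\to2$. Since the sequence is arbitrary, these bounds hold uniformly under (5.4) once $c_0$ is small. Finally, (5.8) turns the resolvent bound in $H$ into (5.5). ∎

## 6. Space-time estimate via freezing the coefficients in time

In this section $U$ is the Batchelor vortex.

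**Proposition 6.1.** *Assume (5.4), with $c_0$ small enough, and let $0<S\le\varepsilon^{-2}$. Suppose that $f\in L^2(0,S;H^2)\cap H^1(0,S;H)$ solves*

$$
\partial_sf=A(\varepsilon^2s)f+G,\qquad f(0)=\alpha f_*,\quad \alpha\in\mathbb C.
$$

*Then*

$$
|\alpha|\le Ce^{-2bS}\|f(S)\|+C\int_0^S\Big(e^{-c/\varepsilon^2}\|f(s)\|_D+\|G(s)\|\Big)ds. \tag{6.1}
$$

*Proof.* **Step 1. Variation of the coefficients.** The profiles (1.2) are holomorphic in $\tau$ near the set $\{\operatorname{dist}(\tau,[0,1])\le1/8\}$, and they satisfy (5.1) uniformly on it. By Lemmas 5.2 and 8.1, $A(\tau)$ is holomorphic there, with $\|A(\tau)f\|\le C\|f\|_D$.

Let $A^{(n)}$ be the Taylor coefficients of $A$ at $\tau=0$. Cauchy's estimates give, for $n\ge0$ and $0\le\tau\le1$,

$$
\|A^{(n)}f\|\le C8^n\|f\|_D,\qquad
\Big\|\Big(A(\tau)-\sum_{n'\le n}\tau^{n'}A^{(n')}\Big)f\Big\|\le C(8\tau)^{n+1}\|f\|_D. \tag{6.2}
$$

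**Step 2. The frozen adjoint problems.** For $z\in\mathcal A$, put $R(z)=(z-A(0))^{-1}$. Define linear functionals on $H$, holomorphic in $z$, by

$$
F_0(z)=\langle R(z)\,\cdot\,,g_*\rangle,\qquad F_j(z)=\sum_{n=1}^j(\partial_z^nF_{j-n})(z)\,A^{(n)}R(z)\quad(j\ge1).
$$

Set

$$
\Phi_j(s)=\frac1{2\pi i}\oint_\Gamma e^{-zs}F_j(z)\,dz.
$$

Integration by parts on $\Gamma$ shows that multiplying $\Phi_j$ by $s^n$ amounts to replacing $F_j$ by $\partial_z^nF_j$. Therefore, on the domain of $A(0)$,

$$
\Phi_j'+\sum_{n=0}^js^n\,\Phi_{j-n}A^{(n)}=0\qquad(j\ge0). \tag{6.3}
$$

For $j=0$ this uses $\oint_\Gamma e^{-zs}dz=0$. By (5.6), we also have $|\Phi_0(0)f_*|\ge1$.

**Step 3. Bounds for fixed $j$.** Fix an integer $N\ge1$. For $0\le j\le N$, let $M_j$ be the supremum of $\|F_j\|$ on the annulus

$$
\big||z-z_0|-2b\big|\le b(1-j/N).
$$

On this annulus, Cauchy's estimate on discs of radius $nb/N$ gives

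$$
\|\partial_z^nF_{j-n}\|\le n!\,\Big(\frac N{nb}\Big)^nM_{j-n}\le (N/b)^nM_{j-n}.
$$

By (5.5) and (6.2), it follows that $M_0\le C$ and $M_j\le\sum_{n=1}^j(CN)^nM_{j-n}$. Induction gives $M_j\le M_0(2CN)^j$. Since $\operatorname{Re}z\ge2b$ on $\Gamma$, we conclude that

$$
\|\Phi_j(s)\|\le C(C_1N)^je^{-2bs}\qquad(0\le j\le N,\ s\ge0), \tag{6.4}
$$

with constants independent of $j$ and $N$.

**Step 4. Summation.** Put $\Phi=\sum_{j=0}^N\varepsilon^{2j}\Phi_j$. By (6.3),

$$
\Phi'+\Phi A(\varepsilon^2s)=\sum_{j=0}^N\varepsilon^{2j}\Phi_j\Big(A(\varepsilon^2s)-\sum_{n\le N-j}(\varepsilon^2s)^nA^{(n)}\Big).
$$

For $1\le n\le N+1$ we have $s^ne^{-2bs}\le(N/b)^n$. Hence (6.2) and (6.4) give, for $0\le s\le\varepsilon^{-2}$,

$$
\big|\big(\Phi'+\Phi A(\varepsilon^2s)\big)f\big|\le C(N+1)(C_2N\varepsilon^2)^{N+1}\|f\|_D.
$$

Take $N=\lfloor c_1\varepsilon^{-2}\rfloor$ with a small fixed $c_1>0$, and reduce $c_0$ so that $N\ge1$. Then

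$$
\|\Phi(s)\|\le Ce^{-2bs},\qquad |\Phi(0)f_*|\ge\tfrac12,\qquad
\big|\big(\Phi'+\Phi A(\varepsilon^2s)\big)f\big|\le Ce^{-c/\varepsilon^2}\|f\|_D.
$$

Integrating $\frac d{ds}\big(\Phi(s)f(s)\big)$ over $[0,S]$ gives (6.1). ∎

## 7. Spectral and nonlinear instability

### 7.1. Proof of Theorem 1.1

Take $h=h_0$ in (3.4). Then $k=-k_0q\nu^{1/2}$ with $k_0=\frac{h_0}8(m/2)^{1/2}$. If $\nu\le c(1+q)^{-4}$ with $c$ small, then (5.4) holds.

By Proposition 5.1, $A(0)$ has an eigenvalue $z$ with $\operatorname{Re}z\ge4b$. In the original variables, we obtain a nonzero pair $(\omega_3,u_3)\in H^2$ which solves (3.1)–(3.3) at $\tau=0$, with $\partial_t$ replaced by

$$
\sigma=(m\nu/2)^{1/2}z-i\Sigma(0,0).
$$

In particular $\operatorname{Re}\sigma\ge c\nu^{1/2}$. It remains to check that this pair gives a square integrable solution of (1.5). In this verification $\nu$ and $k$ are fixed.

By (3.2) and Lemma 8.1, $u_h/r\in L^2$. Hence $(1+r)Q\in L^2$. The operators in (3.3) are convolutions with integrable kernels which decay exponentially, so $(1+r)p\in L^2$. Thus each equation in (3.1) has the form

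$$
(\sigma+\nu k^2+i\Sigma-\nu\Delta)v=g,\qquad (1+r)g\in L^2.
$$

Kato's inequality gives $|v|\le(\operatorname{Re}\sigma-\nu\Delta)^{-1}|g|$. Hence $r\omega_3$ and $ru_3$ belong to $L^2$, and Lemma 8.1 shows that $u_h\in L^2$. Since $\operatorname{curl}u_h=\omega_3$ and $\operatorname{div}u_h=-iku_3$, we get $u_h\in H^3$, and the field $(u_h,u_3)e^{ikx_3}$ is divergence free.

Let $Ee^{ikx_3}$ be the left side of the first equation in (1.5). Then $E\in L^2(\mathbb R^2)$. The two equations in (3.1) say that $\operatorname{curl}E_h=0$ and $E_3=0$. Equation (3.3) says that $\operatorname{div}E_h+ikE_3=0$. Thus $E_h$ is harmonic and square integrable, so $E=0$. Elliptic regularity gives $\hat u=(u_h,u_3)\in H^\infty$. ∎

### 7.2. Proof of Theorem 1.2

Take $m=m_0$. Constants may now depend on $q_0$ and $l$. Since $q_0\le q\le C\nu^{-1/4}$, the changes of variables in Section 3.2 alter norms by factors of at most $\nu^{-C}$.

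**Step 1. The initial perturbation.** Let $J\subset(-\infty,0)$ be the interval of those $k$ for which $|h-h_0|<c_0$. Choose a nonzero $\alpha\in C_c^\infty(J)$, and write $f_*=(\zeta_*,\eta_*)$. For $k\in J$, prescribe the Fourier transform in $x_3$ of $(\omega_3,u_3)$ to be

$$
\alpha(k)\big(\zeta_*,\ 4q^{-1}\eta_*\big)(x_1/\varepsilon,x_2/\varepsilon).
$$

Define $u_h$ by (3.2), and add the complex conjugate field. The result $u_*$ is real, divergence free and in $H^\infty(\mathbb R^3)$, and $\|u_*\|_{H^l}\le\nu^{-C}\|\alpha\|_{L^2}$. We normalize it so that $\|u_*\|_{H^l}=1$. Then $\|\alpha\|_{L^2}\ge\nu^C$.

**Step 2. Smoothing.** Let $u$ be the maximal smooth solution of (1.4) with initial value $\delta u_*$. All spatial derivatives of $U$ are bounded, uniformly in $t$, $\nu$ and $q\ge q_0$. The standard energy estimate therefore gives

$$
\frac d{dt}\|u\|_{H^3}^2+2\nu\|\nabla u\|_{H^3}^2\le C\big(1+\|u\|_{H^3}\big)\|u\|_{H^3}^2.
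$$

As long as $\|u\|_{H^3}\le1$, splitting the frequencies at $C\nu^{-1/2}$ yields

$$
\frac d{dt}\|u\|_{H^3}^2+\|u\|_{H^3}^2\le C\nu^{-3}\|u\|_{L^2}^2.
$$

Hence, on any interval $[0,t_1]$ on which $\|u\|_{H^3}\le1$,

$$
Y:=\sup_{[0,t_1]}\|u\|_{H^3}\le C\Big(\delta+\nu^{-3/2}\sup_{[0,t_1]}\|u\|_{L^2}\Big). \tag{7.1}
$$

For the linearized equation, (7.1) holds without any smallness condition.

**Step 3. The lower bound.** Let $t_1\le\nu^{-1}$ and $S=m\varepsilon^2t_1/2$, so that $S\le\varepsilon^{-2}$. Take the Fourier transform of (1.4) in $x_3$, and project onto the azimuthal wave number $m$. For almost every $k\in J$, the resulting function $f$ satisfies the hypotheses of Proposition 6.1, with $f(0)=\delta\alpha(k)f_*$.

The force $G$ comes from the third components of $\mathbb P(u\cdot\nabla u)$ and of its curl. By Plancherel's theorem, for each $s\in[0,S]$,

$$
\big\|\|f(s)\|_D\big\|_{L^2(J)}\le\nu^{-C}Y,\qquad \big\|\|G(s)\|\big\|_{L^2(J)}\le\nu^{-C}Y^2.
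$$

Taking the $L^2(J)$ norm in (6.1), we find a constant $c_2>0$ such that

$$
\delta\le\nu^{-C}\Big[\big(e^{-2bS}+e^{-c_2\nu^{-1/2}}\big)Y+Y^2\Big]. \tag{7.2}
$$

For the linearized equation the term $Y^2$ is absent. In that case take $\delta=1$ and $t_1=\nu^{-1}$, so that $S=\varepsilon^{-2}$. Then (7.1) and (7.2) give the linear growth.

For the nonlinear equation, take $S=b^{-1}\log(1/\delta)$. If $\delta\ge\exp(-c\nu^{-1/2})$ with $c$ small, then $S\le\varepsilon^{-2}$ and $e^{-c_2\nu^{-1/2}}\le\delta$. The corresponding time satisfies $t_1\le C\nu^{-1/2}\log(1/\delta)$.

Suppose that $\|u\|_{L^2}<\delta^{2/3}$ at all times $t\le t_1$ at which the solution exists. If $\delta$ is below a sufficiently high power of $\nu$, then (7.1) and a continuity argument show that $u$ exists on $[0,t_1]$, with

$$
Y\le C\nu^{-3/2}\delta^{2/3}<1.
$$

Now (7.2) gives $\delta\le\nu^{-C'}\delta^{4/3}$, with $C'$ independent of $\delta$. This is false when $\delta<\nu^{3C'}$. Hence $\|u\|_{L^2}$ reaches $\delta^{2/3}$ at some time $t\le t_1$, while the solution is still smooth. ∎

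## 8. Appendix

### 8.1. Weighted elliptic estimates

For $m\ge2$ and $f\in L^2_m$, set

$$
Kf(\rho)=\frac{\rho^2}{2m}\int_0^\infty\min(t,t^{-1})^m\,f(\rho t)\,t\,dt.
$$

**Lemma 8.1.** *The function $Kf$ is the only solution of $-\Delta\psi=f$ with $(1+\rho^2)^{-1}\psi\in L^2_m$. It satisfies*

$$
|\rho\partial_\rho Kf|\le mK|f|,\qquad \|\rho^{-j}K|f|\|\le\frac{\|\rho^{2-j}f\|}{m^2-1}\quad(j=0,1,2), \tag{8.1}
$$

$$
\big\|(1+\varepsilon^2\rho^2)^{-1}K|f|\big\|\le\frac{2}{m^2-1}\|\varpi f\|. \tag{8.2}
$$

*Proof.* The formula for $K$ is the Green representation for $-\partial_\rho^2-\rho^{-1}\partial_\rho+m^2\rho^{-2}$, with kernel $\frac1{2m}\min(\rho/\rho',\rho'/\rho)^m$. Differentiating this kernel gives the pointwise bound. Uniqueness holds because no nontrivial combination of $\rho^{m}$ and $\rho^{-m}$ lies in the stated class.

By Minkowski's inequality and $\|F(t\,\cdot)\|=t^{-1}\|F\|$, the second bound in (8.1) holds with the constant

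$$
\frac1{2m}\int_0^\infty\min(t,t^{-1})^m\,t^{j-2}\,dt=\frac1{m^2-(j-1)^2}.
$$

For (8.2), apply (8.1) with $j=0$ to $f\mathbf 1_{\varepsilon\rho\le1}$, and with $j=2$ to $f\mathbf 1_{\varepsilon\rho>1}$. ∎

### 8.2. A Schrödinger operator with a complex potential

**Lemma 8.2.** *Let $V$ be either $\rho^2$ or a bounded, smooth, nonnegative radial function, with $|\nabla V|^2\le C_VV$. For $\mu>0$ and $|\vartheta|\le\pi/2$, define $S=-\mu\Delta+e^{i\vartheta}V$ on $\{f\in H:\Delta f,\,Vf\in H\}$. Then*

$$
\mu\|\Delta f\|+\|Vf\|\le2\|Sf\|+2(C_V\mu)^{1/2}\|f\|. \tag{8.3}
$$

*For $R>0$, the operator $S+R$ is invertible, and*

$$
\|(S+R)^{-1}\|\le R^{-1},\qquad \|V(S+R)^{-1}\|\le2+2(C_V\mu)^{1/2}R^{-1}.
$$

*Proof.* By density, we may take $f$ in the Schwartz class. Put $x=\mu\|\Delta f\|$ and $y=\|Vf\|$. Integration by parts gives

$$
\|Sf\|^2\ge x^2+y^2+2\mu\cos\vartheta\,\|V^{1/2}\nabla f\|^2-2\mu\|\nabla f\|\,\|f\nabla V\|.
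$$

The third term is nonnegative. The last one is at most

$$
2(C_V\mu)^{1/2}(xy)^{1/2}\|f\|\le\tfrac12(x^2+y^2)+C_V\mu\|f\|^2
$$

in absolute value. This proves (8.3).

Since $\operatorname{Re}\langle Sf,f\rangle\ge0$, we have $\|(S+R)f\|^2\ge\|Sf\|^2+R^2\|f\|^2$. These estimates are uniform in $\vartheta$. Invertibility therefore follows from the self-adjoint case $\vartheta=0$ by the method of continuity, and the two resolvent bounds follow as well. ∎

### 8.3. Stability of isolated eigenvalues

We use the following Fredholm criterion [Ka, Ch. IV, §5]. Let $A$ be a closed operator and $\mathcal O\subset\mathbb C$ a connected open set. Suppose that $z-A$ has closed range and finite-dimensional kernel for all $z\in\mathcal O$, and is invertible for one such $z$. Then the spectrum of $A$ in $\mathcal O$ consists of isolated eigenvalues.

The next lemma is a version of a standard argument; compare [Ka, Ch. VIII] and [VH].

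**Lemma 8.3.** *Let $A_j$ and $A_\infty$ be closed operators on $H$, and let $\mathcal O\subset\mathbb C$ be open. Assume the following, with (H1) and (H2) holding along every subsequence.*

- *(H1) If $f_j\rightharpoonup f$ and $A_jf_j\rightharpoonup g$, then $f$ lies in the domain of $A_\infty$ and $A_\infty f=g$.*
- *(H2) If $z_j\to z\in\mathcal O$, $f_j\rightharpoonup0$ and $(z_j-A_j)f_j\to0$, then $f_j\to0$.*
- *(H3) The spectra of $A_j$ and $A_\infty$ in $\mathcal O$ consist of isolated eigenvalues.*

*Let $E\subset\mathcal O$ be a compact subset of the resolvent set of $A_\infty$. Then for large $j$ the resolvents $(z-A_j)^{-1}$ exist and are uniformly bounded on $E$, and they converge weakly to $(z-A_\infty)^{-1}$. Riesz projections over circles in $E$ converge weakly. Every eigenvalue of $A_\infty$ in $\mathcal O$ is a limit of eigenvalues of $A_j$.*

*Proof.* Suppose that, along a subsequence, there are $z_j\in E$ and $f_j$ with $\|f_j\|=1$ and $(z_j-A_j)f_j\to0$. We may assume that $z_j\to z$ and $f_j\rightharpoonup f$. By (H1), $(z-A_\infty)f=0$, so $f=0$. This contradicts (H2).

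Hence $\|(z-A_j)f\|\ge c\|f\|$ for $z\in E$ and large $j$. By (H3), the resolvents exist and are uniformly bounded. By (H1), every weak limit point of $(z-A_j)^{-1}g$ equals $(z-A_\infty)^{-1}g$. Dominated convergence gives the statement on Riesz projections.

For a small circle around an eigenvalue of $A_\infty$, the limiting projection is nonzero. So $A_j$ has an eigenvalue inside that circle for all large $j$. ∎
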